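# The Chen–Donaldson–Sun theorem for decompositions of the first Chern class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Donaldson and Sun proved that a Fano manifold which is polystable with respect to special test configurations is Kähler–Einstein. We prove that the same test configurations govern the coupled Kähler–Einstein equations, for every decomposition of the first Chern class into Kähler classes and with no uniformity assumption. The existence theorem holds equivariantly and for all log Fano pairs. We also show that the conjecture of Hultgren and Witt Nyström, which uses different test objects, is false as stated.

## 1. Introduction

Let $(X,\Delta)$ be a complex log Fano pair of dimension $n$: a projective klt pair with $\Delta$ an effective $\mathbb Q$-divisor and $-(K_X+\Delta)$ ample. A *decomposition* is a tuple of ample classes $\alpha_1,\dots,\alpha_k\in\operatorname{Pic}(X)_{\mathbb R}$ with sum $-(K_X+\Delta)$. On a Fano manifold these are arbitrary Kähler classes with sum $c_1(X)$.

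Following Hultgren and Witt Nyström [HWN], a *coupled Kähler–Einstein (cKE) metric* is a tuple of positive currents $\omega_i\in\alpha_i$ with bounded potentials such that
$$\operatorname{Ric}\omega_1=\dots=\operatorname{Ric}\omega_k=\omega_1+\dots+\omega_k+[\Delta].$$
The precise meaning is equation (2) below with $s=1$. If $X$ is smooth and $\Delta=0$, the $\omega_i$ are smooth Kähler forms [HWN, §2]. For $k=1$ this is the Kähler–Einstein equation.

Let $A$ be the log discrepancy function of $(X,\Delta)$, and let $\mathrm{Val}^\circ$ be the set of nontrivial valuations with $A<\infty$. For an ample $\mathbb Q$-divisor $L$ put
$$\operatorname{vol}(L;v\ge t)=\lim_m \frac{n!}{m^n}\dim\{\sigma\in H^0(mL):v(\sigma)\ge mt\},$$
$$W_L(v)=\int_0^\infty\operatorname{vol}(L;v\ge t)\,dt,\qquad S_L(v)=W_L(v)/L^n .$$
The function $W_L$ is homogeneous of degree $n+1$ in $L$, and increases when an ample class is added to $L$. Hence $S_L$ extends to real ample classes, and $S_{L'}(v)/S_L(v)\to1$ uniformly in $v$ as $L'\to L$. Set
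$$S=\sum_iS_{\alpha_i},\qquad \beta=A-S,\qquad \delta=\inf_{\mathrm{Val}^\circ}A/S .$$

A test configuration $\mathcal X\to\mathbb C$ of $(X,\Delta)$ is *special* if it is anticanonically polarized and $(\mathcal X,\Delta_{\mathcal X}+X_0)$ is plt. For Fano manifolds these are the test configurations of [CDS]. Such an $\mathcal X$ is determined by the restriction $v_{\mathcal X}$ of $\operatorname{ord}_{X_0}$ to $\mathbb C(X)$. For $k=1$, the number $\beta(v_{\mathcal X})$ is a positive multiple of the Futaki invariant of $\mathcal X$ [Fu, Li1].

### Previous results

For $k=1$, K-polystability implies existence. This is due to Chen–Donaldson–Sun [CDS] and Tian [Ti] for manifolds, and to Datar–Székelyhidi [DS] equivariantly. For log Fano pairs it follows from the work of Li–Tian–Wang [LTW], Li [Li2] and Liu–Xu–Zhuang [LXZ].

For general $k$ and rational classes, Hultgren and Witt Nyström defined a notion of K-polystability and conjectured that it implies existence [HWN, Conjecture 1.16]. Existence criteria are known for toric manifolds [Hu] and for classes of horosymmetric manifolds [DH]. The general existence theorems all assume *uniform* stability and smooth $X$:

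- Zhang [Zh] proved existence when $\delta>1$.
- Fujita and Hashimoto [FH] proved, for rational classes, that existence is equivalent to reduced uniform coupled Ding stability.
- Aoi and Nakamura [AN] gave another uniform criterion when $\operatorname{Aut}(X)$ is finite.

Removing uniformity is not a formal step. For constant scalar curvature metrics the uniform correspondence is known [BoJ, Tr], while a disproof of the original conjecture has been announced [Liu].

### New results

**Theorem A.** *Let $(X,\Delta)$ be a log Fano pair with a decomposition $(\alpha_i)$. Let $G\subset\operatorname{Aut}(X,\Delta)$ be a connected reductive group, possibly trivial.*

1. *Suppose that $\beta(v_{\mathcal X})\ge0$ for every $G$-equivariant special test configuration $\mathcal X$, with equality only for products. Then a cKE metric exists.*
2. *More precisely, if no cKE metric exists, then $\delta\le1$ and $\delta=A(v_{\mathcal X})/S(v_{\mathcal X})$ for some $G$-equivariant special test configuration $\mathcal X$. If $\delta=1$, it can be chosen not to be a product.*
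3. *If $X$ is smooth and $\Delta=0$, the converse of (1) holds.*

The theorem of [CDS] is the case of (1) with $k=1$, $G=\{1\}$, $X$ smooth and $\Delta=0$. Compared with [FH], Theorem A removes uniformity, rationality and smoothness from the existence statement. It also tests a single special degeneration instead of a tuple of arbitrary ones. We do not prove the converse for singular pairs.

**Theorem B.** *Let $X$ be the blow-up of $\mathbb P^3\times\mathbb P^3$ along the diagonal. There is a decomposition of $-K_X$ into eleven ample $\mathbb Q$-divisors which is K-polystable in the sense of [HWN] and admits no cKE metric. Thus [HWN, Conjecture 1.16] is false.*

The definition in [HWN] requires all $k$ classes to extend to ample classes on one total space. The degeneration in Theorem A need not have this property.

The proof of Theorem A has two parts. In §3 we extract an exact minimizer of $A/S$ from a divergent sequence of metrics, building on the variational methods of [BBJ, DZ]. In §4 we adapt the strategy of [LXZ], applying their finite generation theorem on a projective bundle over $X$ to treat all the $\alpha_i$ at once.

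## 2. Notation and quoted results

### Groups

Let $T$ be a maximal torus of the centralizer of $G$ in $\operatorname{Aut}(X,\Delta)$. To prove (1) and (2) we may replace $G$ by $GT$. Then $T$ is central in $G$, and every one-parameter subgroup commuting with $G$ lies in $T$. Fix a maximal compact subgroup $G_c\subset G$.

A real cocharacter $\xi\in N_{\mathbb R}(T)$ defines the valuation $\mathrm{wt}_\xi(\sum f_\chi)=\min_{f_\chi\neq0}\langle\chi,\xi\rangle$, where $f_\chi$ denotes a rational eigenfunction of weight $\chi$. These are exactly the $T$-invariant valuations that are trivial on $\mathbb C(X)^T$. The *flow of $\xi$* is the family $g_r\in T$ with $\chi(g_r)=e^{-r\langle\chi,\xi\rangle/2}$. For an eigenfunction $f$,
$$|f\circ g_r|^2=e^{-r\,\mathrm{wt}_\xi(f)}|f|^2. \tag{1}$$

### Algebraic results

A *complement* is an effective $\Gamma\sim_{\mathbb Q}-(K_X+\Delta)$ with $(X,\Delta+\Gamma)$ lc. A valuation $v$ is an *lc place* of $\Gamma$ if $A(v)=v(\Gamma)$. An *$m$-basis divisor* of $L$ is $(mN)^{-1}\sum\operatorname{div}\sigma_l$, where $\sigma_1,\dots,\sigma_N$ is a basis of $H^0(mL)$.

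**(A1)** [BlJ, §§2–3; AZ, Lemma 3.1]. Given an ample $L$ and $\eta>0$, for large divisible $m$ every $m$-basis divisor $B$ satisfies $v(B)\le(1+\eta)S_L(v)$ for all $v\in\mathrm{Val}^\circ$. If the bases are compatible with the filtration defined by $v$, then $v(B)\to S_L(v)$ as $m\to\infty$. Any two filtrations have a common compatible basis.

**(A2)** [Xu, Theorem 1.1]. On a klt pair, the log canonical threshold of a graded sequence of ideals, if finite, is computed by a quasi-monomial valuation.

**(A3)** [LXZ, Theorem 4.2]. Let $v$ be monomial on a log smooth model $(Y,\Lambda)$ of a log Fano pair. Suppose $v$ is an lc place of a complement whose strict transform on $Y$ dominates an effective ample $\mathbb Q$-divisor containing no stratum of $\Lambda$. Then the associated graded ring along $v$ of the anticanonical ring, taken in sufficiently divisible degrees, is finitely generated, and the central fibre of the induced degeneration is klt.

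If moreover $v$ is divisorial and integer valued, the Rees construction gives a special test configuration with $v_{\mathcal X}=v$. It is $G$-equivariant if $v$ is $G$-invariant.

### Analytic results

Choose $G_c$-invariant Kähler forms $\theta_i\in\alpha_i$, and put $\theta=\sum\theta_i$ and $V_i=\alpha_i^n$. Let $\mu$ be the adapted probability measure with $\operatorname{Ric}\mu=\theta+[\Delta]$. We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$. When necessary we pull back to a $G$-equivariant log resolution $\widetilde X$, on which $\mu$ has an $L^q$ density for some $q>1$.

Let $E_i$ be the Monge–Ampère energy on $\theta_i$-psh functions, with $E_i(0)=0$ and derivative $\mathrm{MA}_i(u)=V_i^{-1}(\theta_i+dd^cu)^n$. For $0<s\le1$ and a tuple $\varphi=(\varphi_i)$ with sum $\Phi$, put
$$\mathcal F_s(\Phi)=-\frac1s\log\int e^{-s\Phi}d\mu,\qquad D_s(\varphi)=\mathcal F_s(\Phi)-\sum E_i(\varphi_i),$$
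$$J(\varphi)=\sum\big(\sup\varphi_i-E_i(\varphi_i)\big).$$
Adding constants to the $\varphi_i$ changes neither $D_s$ nor $J$. Call $\varphi$ *normalized* if $\sup\varphi_i=0$ for all $i$. Let $\mathcal B$ be the set of bounded tuples and $\mathcal B^c$ the subset of $G_c$-invariant ones. The Euler–Lagrange system of $D_s$ is
$$\mathrm{MA}_i(\varphi_i)=\frac{e^{-s\Phi}\mu}{\int e^{-s\Phi}d\mu},\qquad 1\le i\le k. \tag{2}$$

**(P1)** [BBEGZ, §1]. Each $E_i$ is concave and upper semicontinuous. The normalized tuples with $J\le C$ form an $L^1$-compact set. On this set $(s,\varphi)\mapsto e^{-s\Phi}$ is continuous into $L^p(\mu)$ for every $p<\infty$. For small $s_0>0$, the integral $\int e^{-s_0\Phi}d\mu$ is bounded over all normalized tuples.

**(P2)** [Bn; BBEGZ, §4 and Appendix C]. Bounded $\theta_i$-psh functions are joined by a unique psh geodesic. It is Lipschitz in time, and $E_i$ is affine along it. The functional $\mathcal F_1$ is convex along bounded $\theta$-subgeodesics. Since $s\le1$, it follows that $D_s$ is convex along tuples of geodesics.

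**(P3)** (The Ross–Witt Nyström correspondence, [DZ, §3].) Let $(u_t)_{t>0}$ be a finite energy $\theta_i$-subgeodesic with $u_t\le Ct$ and $u_t\to0$ in $L^1$ as $t\to0$. Its Legendre transform $\psi_\tau=\inf_{t>0}(u_t-t\tau)$ is concave and nonincreasing in $\tau$. It is $\theta_i$-psh below a threshold $\tau^+$ and $-\infty$ above it. With non-pluripolar masses,
$$\lim_{t\to\infty}\frac{E_i(u_t)}t\le\tau^++\frac1{V_i}\int_{-\infty}^{\tau^+}\Big(\int(\theta_i+dd^c\psi_\tau)^n-V_i\Big)d\tau. \tag{3}$$

Conversely, let $\psi_\tau$ be a concave, nonincreasing, upper semicontinuous family, equal to $0$ for $\tau\ll0$ and to $-\infty$ for $\tau\gg0$. Suppose each $\psi_\tau$ is the envelope of the nonpositive $\theta_i$-psh functions that are at most $\psi_\tau+O(1)$. Then $u_t=\sup_\tau(\psi_\tau+t\tau)$ is a geodesic ray from $0$, and $E_i(u_t)/t$ equals the right side of (3).

**(P4)** [DX, Theorem 1.1]. Let $\mathcal I$ denote multiplier ideals on $\widetilde X$. If $\theta_L\in c_1(L)$ and $\psi$ is $\theta_L$-psh, then
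$$\lim_m n!\,m^{-n}h^0(\widetilde X,mL\otimes\mathcal I(m\psi))\ge\int(\theta_L+dd^c\psi)^n .$$

**(P5)** [BFJ; BBJ, Appendix B; JM]. The set of valuations $\{A\le1\}$ is compact for pointwise convergence, and divisorial valuations are dense in it. The klt condition gives $A_{\widetilde X}\le CA$. For quasi-psh $\psi$ and divisorial $v$, the generic Lelong number $v(\psi)$ satisfies
$$v(\mathcal I(m\psi))\le m\,v(\psi)\le v(\mathcal I(m\psi))+A_{\widetilde X}(v). \tag{4}$$

By (4), $v\mapsto v(\psi)$ extends continuously to each set $\{A\le C\}$, as the uniform limit of $v(\mathcal I(m\psi))/m$. The extension still satisfies (4), with $CA(v)$ in place of $A_{\widetilde X}(v)$. It is additive, positively homogeneous and order reversing in $\psi$.

## 3. A minimizing valuation

**Lemma 1.** *Suppose $A\ge sS$ on divisorial valuations, and let $s'\in(0,s)$ be rational. If the ample $\mathbb Q$-divisors $L_i$ are close enough to $\alpha_i$ and $m$ is large and divisible, then $(X,\Delta+s'\sum B_i)$ is klt for all $m$-basis divisors $B_i$ of $L_i$. Moreover $\delta\ge s$.*

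*Proof.* Choose $\eta>0$ with $s'(1+\eta)^2<s$, and choose $L_i$ with $S_{L_i}\le(1+\eta)S_{\alpha_i}$. By (A1), $s'\sum v(B_i)<A(v)$ for all divisorial $v$. This is the klt assertion, and it implies $s'\sum v(B_i)\le A(v)$ for every $v\in\mathrm{Val}^\circ$. Take bases compatible with $v$, then let $m\to\infty$, $L_i\to\alpha_i$ and $s'\to s$. ∎

**Lemma 2.** *If $D_s|_{\mathcal B^c}$ has a minimizing sequence with $J$ bounded, then (2) has a solution in $\mathcal B^c$. Every bounded solution of (2) minimizes $D_s$ on $\mathcal B$.*

*Proof.* This is the argument of [BBGZ, HWN]. By (P1) and truncation, a limit $\varphi$ of the normalized sequence minimizes $D_s$ among invariant finite energy tuples.

Let $f$ be continuous and invariant, and let $P_i$ denote the $\theta_i$-psh envelope. Since $P_i(\varphi_i+tf)\le\varphi_i+tf$, the function
$$t\mapsto\mathcal F_s(\Phi+tf)-E_i(P_i(\varphi_i+tf))$$
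is minimal at $0$. The energy term has derivative $\int f\,\mathrm{MA}_i(\varphi_i)$ there [BBGZ, §4]. Both sides of (2) are invariant measures, so (2) follows. By (P1) the right side has an $L^p$ density for some $p>1$, so $\varphi$ is bounded [EGZ].

Now let $u_t$ be a tuple of bounded geodesics starting at a solution $\varphi$. Concavity gives $E_i(u_{i,t})-E_i(\varphi_i)\le\int(u_{i,t}-\varphi_i)\mathrm{MA}_i(\varphi_i)$. With (2), this gives $D_s(u_t)\ge D_s(\varphi)-O(t^2)$. By (P2), $D_s(u_t)\ge D_s(\varphi)$. ∎

**Lemma 3.** *Let $v=\operatorname{ord}_F$ for a prime divisor $F$ over $X$. There are geodesic rays $u_{i,t}$ from $0$ with $E_i(u_{i,t})=tS_{\alpha_i}(v)$ and the following property. In a small chart at a general point of $F=\{z=0\}$, they are bounded above on $\{|z|^2\le e^{-t}\}$, uniformly in $t$. Consequently*
$$D_s(u_t)\le t\,(A(v)/s-S(v))+C. \tag{5}$$
*In particular, if (2) is solvable, then $\delta\ge s$.*

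*Proof.* Let $\tau_i$ be the pseudoeffective threshold of $\alpha_i$ along $F$. For $\tau\le\tau_i$, let $\psi_{i,\tau}$ be the largest $\theta_i$-psh function $u\le0$ with $v(u)\ge\tau$. For $0\le\tau<\tau_i$, the current $\theta_i+dd^c\psi_{i,\tau}-\tau[F]$ has minimal singularities in its class. Its mass is therefore $\operatorname{vol}(\alpha_i-\tau F)$. The second part of (P3) gives the rays and their energies.

By the maximum principle, $\psi_{i,\tau}\le\tau\log|z|^2+C$ in the chart, uniformly for $\tau\in[0,\tau_i]$. This gives the upper bound. In the chart $\mu$ is comparable to $|z|^{2A(v)-2}dV$, so $\mu\{|z|^2\le e^{-t}\}\ge ce^{-tA(v)}$. This proves (5). The last assertion follows from (5) and Lemmas 2 and 1. ∎

Let $\mathcal K$ be the compact set of $G$-invariant valuations with $A\le1$.

**Lemma 4.** *If $\psi$ is quasi-psh and $G_c$-invariant, and $\int e^{-\psi}d\mu=\infty$, then $\max_{v\in\mathcal K}v(\psi)\ge1$.*

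*Proof.* Suppose the maximum is less than $1/p$ for some $p>1$. The ideal $\mathcal I(m\psi)$ is $G_c$-invariant, hence $G$-invariant. Since $G$ is connected, each prime divisor $F$ appearing in an equivariant log resolution of this ideal and of the pair is invariant. By (4), $\frac pm\operatorname{ord}_F\mathcal I(m\psi)<A(F)$.

Locally put $\psi_m=\frac1m\log\sum|f_a|^2$, where the $f_a$ generate $\mathcal I(m\psi)$. The preceding inequalities show that $e^{-\psi_m}\in L^p(\mu)$. By definition of the ideal, $e^{\psi_m-\psi}\in L^m(dV)$. For large $m$, Hölder's inequality gives $e^{-\psi}\in L^1(\mu)$, a contradiction. ∎

**Proposition 5.** *Let $s_j\to s$ in $(0,1]$ and let $\kappa\ge0$. Let $\varphi^j\in\mathcal B^c$ be normalized, with*
$$J(\varphi^j)\to\infty,\qquad D_{s_j}(\varphi^j)\le-\kappa J(\varphi^j).$$
*Pass to a subsequence with $\varphi_i^j\to\varphi_i$ in $L^1$, and put $\Phi=\sum\varphi_i$. Then there is a $G$-invariant $v\in\mathrm{Val}^\circ$ with*
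$$A(v)/s+\kappa\le S(v)\qquad\text{and}\qquad v(\Phi)>A(v)/s .$$

*Proof.* **Step 1: a limiting ray.** Put $b=1+\kappa$. Let $u^j_{i,t}$, for $0\le t\le J(\varphi^j)$, be the geodesic from $0$ to $\varphi^j_i$. It is invariant, lies between $\varphi_i^j$ and $0$, and is convex and nonincreasing in $t$. By (P2),
$$\sum_iE_i(u^j_{i,t})=-t,\qquad \mathcal F_{s_j}\Big(\sum_iu^j_{i,t}\Big)\le-bt .$$

The functions $t\mapsto\int u^j_{i,t}\,dV$ are convex and uniformly bounded. By monotonicity, the paths are therefore locally equi-Lipschitz from $(0,\infty)$ to $L^1$. A subsequence converges, for every $t>0$, to invariant subgeodesics with $\varphi_i\le u_{i,t}\le0$. Put $U_t=\sum u_{i,t}$. By (P1),
$$\sum_iE_i(u_{i,t})\ge-t,\qquad \mathcal F_s(U_t)\le-bt. \tag{6}$$
The first inequality implies that $u_{i,t}\to0$ in $L^1$ as $t\to0$.

For $\tau\le0$, let $\psi_{i,\tau}$ and $\Psi_\tau$ be the Legendre transforms of $u_{i,t}$ and $U_t$. They are quasi-psh and invariant, and
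$$\varphi_i\le\psi_{i,\tau}\le0,\qquad\Phi\le\Psi_\tau\le0,\qquad \Psi_{\tau_1+\dots+\tau_k}\ge\sum_i\psi_{i,\tau_i}. \tag{7}$$

**Step 2: the valuation.** We have $U_t\ge\Psi_\tau+t\tau$. So (6) forces $\int e^{-s\Psi_\tau}d\mu=\infty$ for $-b<\tau\le0$. Lemma 4 gives $\max_{\mathcal K}v(\Psi_\tau)\ge1/s$ for these $\tau$.

For $v\in\mathcal K$, the functions $\tau\mapsto v(\Psi_\tau)$ are convex and lie between $0$ and $\max_{\mathcal K}v(\Phi)$. They are thus equi-Lipschitz near $-b$. Hence some $v\in\mathcal K$ satisfies $v(\Psi_{-b})\ge1/s\ge A(v)/s$. In particular $v$ is nontrivial.

As $\tau\to-\infty$, the functions $\Psi_\tau$ increase almost everywhere to $\lim_{t\to0}U_t=0$. By semicontinuity of singularity exponents [DK], for each $m$ the ideal $\mathcal I(m\Psi_\tau)$ is trivial for $\tau\ll0$. So $v(\Psi_\tau)\to0$, by (4). A supporting line of $\tau\mapsto v(\Psi_\tau)$ at $-b$ therefore has positive slope. Rescale $v$ to make this slope $1$. Then
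$$v(\Psi_\tau)\ge A(v)/s+\tau+b\qquad(\tau\le0). \tag{8}$$
Taking $\tau=0$ gives $v(\Phi)>A(v)/s$.

Put $c_i=\sup_{\tau\le0}(\tau-v(\psi_{i,\tau}))\in(-\infty,0]$. By (7) and (8),
$$\sum c_i\le-A(v)/s-b. \tag{9}$$

**Step 3: the energies.** Let $L$ be a $\mathbb Q$-divisor with $L-\alpha_i$ ample, and choose $\theta_L\ge\theta_i$ in its class. By (4), sections of $mL\otimes\mathcal I(m\psi_{i,\tau})$ have $v$-value at least $m(\tau-c_i)-O(1)$. By (P4), for almost every $\tau\in(c_i,0)$,
$$\int(\theta_i+dd^c\psi_{i,\tau})^n\le\operatorname{vol}(L;v\ge\tau-c_i).$$
For all $\tau$ this mass is at most $V_i$. So (3), with $\tau^+=0$, gives $\lim E_i(u_{i,t})/t\le W_L(v)/V_i+c_i$. Let $L\to\alpha_i$, sum over $i$, and use (6) and (9). We obtain
$$-1\le S(v)-A(v)/s-1-\kappa. \qquad ∎$$

**Proposition 6.** *Suppose there is no cKE metric. Then $0<\delta\le1$, and $A(v)=\delta S(v)$ for some $G$-invariant $v\in\mathrm{Val}^\circ$. If $\delta=1$, we can choose $v$ different from every $\mathrm{wt}_\xi$, $\xi\in N_{\mathbb R}(T)$.*

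*Proof.* Let $\gamma$ be the supremum of those $s\in(0,1]$ for which $D_s$ is bounded below on $\mathcal B^c$. By (P1), $\gamma>0$.

Suppose $D_s$ is bounded below on $\mathcal B^c$ and $0<s'<s$. Write $s'=\lambda s_0+(1-\lambda)s$, with $s_0<s'$ as in (P1). Hölder's inequality gives $D_{s'}\ge(\lambda s_0/s')J-C$ on $\mathcal B^c$. By Lemmas 2 and 3, $\delta\ge s'$. Hence $\delta\ge\gamma$.

If $\gamma<1$, take $s_j\downarrow\gamma$ and normalized $\varphi^j\in\mathcal B^c$ with $D_{s_j}(\varphi^j)\le-j$. By (P1), $J(\varphi^j)\to\infty$. Proposition 5 with $\kappa=0$ gives $A(v)\le\gamma S(v)$, which proves the proposition in this case. From now on assume $\gamma=1$, so that $\delta\ge1$.

**Invariance under $T$.** For $g\in T$, write $g^*\theta_i=\theta_i+dd^cp_{i,g}$ with $\sup p_{i,g}=0$. Put $p_g=\sum p_{i,g}$ and $(g\cdot\varphi)_i=\varphi_i\circ g+p_{i,g}$. This operation preserves $\mathcal B^c$, because $T$ is central. We have
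$$E_i((g\cdot\varphi)_i)=E_i(\varphi_i)+E_i(p_{i,g}),\qquad g^*\mu=e^{-p_g+\mathcal F_1(p_g)}\mu. \tag{10}$$
Hence $D_1(g\cdot\varphi)=D_1(\varphi)+D_1(g\cdot0)$.

Suppose $D_1(g\cdot 0)\neq0$. Replacing $g$ by $g^{-1}$ if necessary, we get $D_1(g^j\cdot0)=-cj$ with $c>0$. Also $J(g^j\cdot 0)\le Cj$, and $J(g^j\cdot0)\to\infty$ by (P1). Proposition 5 with $\kappa=c/C$ then contradicts $\delta\ge1$. So $D_1$ is $T$-invariant.

**A balanced sequence.** We can now choose a normalized minimizing sequence $\varphi^j\in\mathcal B^c$ for $D_1$ such that $D_1(\varphi^j)\le0$ and
$$J(g\cdot\varphi^j)\ge J(\varphi^j)-1\qquad\text{for all }g\in T. \tag{11}$$
By Lemma 2, $J(\varphi^j)\to\infty$. Proposition 5 gives an invariant $v$ with $A(v)\le S(v)$ and $v(\Phi)>A(v)$. Thus $\delta=1$ and $v$ computes it. It remains to prove that
$$\mathrm{wt}_\xi(\Phi)\le A(\mathrm{wt}_\xi)\qquad\text{for all }\xi\in N_{\mathbb R}(T). \tag{12}$$

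By (10), (11) and $D_1(g\cdot0)=0$, we have $\sum_i\sup(g\cdot\varphi^j)_i\ge\mathcal F_1(p_g)-1$. Let $B$ be a small closed ball around a general point of $X$. The supremum of a $\theta_i$-psh function exceeds its mean over $B$ by a bounded amount. Letting $j\to\infty$ and using (10), we get
$$\int_B\Big(\Phi\circ g-\log\frac{g^*\mu}{\mu}\Big)d\mu\ge-C_B\qquad\text{for all }g\in T. \tag{13}$$

Let $w=\mathrm{wt}_\xi$, with flow $g_r$, and fix $m$. We bound both terms of the integrand for $r\ge0$. We may choose $B$ to avoid the zeros of the sections $\sigma_0$ and $\rho_0$ below.

Take a linearized very ample $H$ on $\widetilde X$ such that $H\otimes\mathcal I(m\Phi)$ is generated by eigensections $\sigma_a$. Take also an eigensection $\sigma_0$ of $H$ with $w(\sigma_0)=0$. The Ohsawa–Takegoshi theorem gives $m\Phi\le\log\sum|\sigma_a/\sigma_0|^2+C$. By (1),
$$\Phi\circ g_r\le-\tfrac rm\,w(\mathcal I(m\Phi))+C\quad\text{on }B .$$

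Next let $(\rho_a)$ be an eigenbasis of sections of a very ample divisor $-N(K_X+\Delta)$, with $w(\rho_0)=0$. Put $\Omega=\rho_0^{-1}$, a rational $N$-canonical form. Up to a constant, $\mu=\|\rho_0\|^{2/N}|\Omega|^{2/N}$, where $\|\cdot\|$ is the metric with curvature $N\theta$. By (1), the function $\|\rho_0\|^{-2}\le C\sum|\rho_a/\rho_0|^2$ is bounded on $g_rB$, uniformly in $r\geq 0$.

Write $X$ birationally as $X'\times T$. Then $\Omega=f\,(\Omega'\wedge\bigwedge dz_l/z_l)^{\otimes N}$, with $f$ an eigenfunction and $\Omega'$ a rational top form on $X'$. The form $\Omega$ generates $N(K_X+\Delta)$ at the centre of $w$, and $w$ is toric along the fibres $T$. So $A(w)=w(f)/N$, and $g_r^*|\Omega|^{2/N}=e^{-rA(w)}|\Omega|^{2/N}$. Therefore
$$\log(g_r^*\mu/\mu)\ge-rA(w)-C\quad\text{on }B.$$

Letting $r\to\infty$ in (13) gives $w(\mathcal I(m\Phi))\le mA(w)$. Letting $m\to\infty$ proves (12). ∎

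## 4. A special degeneration

Throughout this section $0<\delta\le1$, and a *minimizer* is a $v\in\mathrm{Val}^\circ$ with $A(v)=\delta S(v)$.

**Lemma 7.** *Every minimizer is quasi-monomial.*

*Proof.* We adapt [BlJ, §§3–4]. Apply (A2) to the sequence $\mathfrak a_\bullet$ of valuation ideals of $v$, and normalize the resulting quasi-monomial valuation $w$ by $w(\mathfrak a_\bullet)=1$. Then $w\ge v$ on all ideals, and $A(w)=\operatorname{lct}(\mathfrak a_\bullet)\le A(v)$. It suffices to show that $w\neq v$ implies $S_{\alpha_1}(w)>S_{\alpha_1}(v)$, since this would give $A(w)/S(w)<\delta$.

If $w\ne v$, some section $h$ of an ample line bundle $H$ has $e:=w(h)-v(h)>0$. For a space $V$ of sections put
$$d(V)=\int_0^\infty\dim\frac{\{\sigma\in V:w(\sigma)\ge t\}}{\{\sigma\in V:v(\sigma)\ge t\}}\,dt .$$
This number is nonnegative and increases with $V$. Also $d(hV)=d(V)+e\dim V$.

Fix a rational $\epsilon>0$ with $\alpha_1-\epsilon H$ ample. For rational $L$ near $\alpha_1$, the inclusion $h^{m\epsilon}H^0(m(L-\epsilon H))\subset H^0(mL)$ gives
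$$W_L(w)-W_L(v)\ge\epsilon e\,(L-\epsilon H)^n .$$
Now let $L\to\alpha_1$. ∎

The next two lemmas follow [LXZ, §3].

**Lemma 8.** *For a log Fano pair $(X,\Delta')$ there is $\epsilon_0\in(0,1)$ with the following property. Suppose $\Gamma$ is a complement with $(X,\Delta'+\Gamma)$ klt, and $F_1,\dots,F_l$ are prime divisors over $X$ with $A_{X,\Delta'+\Gamma}(F_j)<\epsilon_0$. Then some complement of $(X,\Delta')$ has all the $F_j$ as lc places.*

*Proof.* By [BCHM] there is a $\mathbb Q$-factorial model $Z\to X$ that extracts exactly the exceptional $F_j$. It is of Fano type, as one sees by pulling back $K_X+\Delta'+(1-\eta)\Gamma$ for small $\eta>0$. Let $F$ be the reduced sum of the $F_j$. Let $C$ be the strict transform of $\Delta'$ with the components of $F$ removed. The crepant pullback of $\Delta'+\Gamma$ is a klt Calabi–Yau boundary dominating $C+(1-\epsilon_0)F$.

Run a $-(K_Z+C+F)$-MMP, ending with $(Z',C'+F')$. The Calabi–Yau boundary persists, so $(Z',C'+(1-\epsilon_0)F')$ is lc. For small $\epsilon_0$, the ACC for log canonical thresholds [HMX, Theorem 1.1] shows that $(Z',C'+F')$ is lc.

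Suppose the MMP ends with a Mori fibre space. Then $F'$ is horizontal, and $K_{Z'}+C'+cF'$ is numerically trivial on a general fibre for some $c\in[1-\epsilon_0,1)$. For small $\epsilon_0$ this contradicts the global ACC [HMX, Theorem 1.5].

So $-(K_{Z'}+C'+F')$ is nef, hence semiample. Adding a general member of its $\mathbb Q$-linear system gives an lc Calabi–Yau pair. By the negativity lemma, its crepant pullback to $Z$ has boundary at least $C+F$. Push this boundary forward to $X$ and subtract $\Delta'$. ∎

For a minimizer $v$, choose a log smooth model $\pi:(Y,\Lambda)\to X$ such that:

- $\Lambda$ contains the exceptional locus and the strict transform of $\Delta$;
- $v$ is monomial at the generic point $\zeta$ of a stratum, in coordinates $y_1,\dots,y_r$, with $\mathbb Q$-linearly independent weights.

Identify the monomial valuations at $\zeta$ with $\mathbb R^r_{>0}$. The function $A$ is linear on this cone.

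**Lemma 9.** *Let $v$ be a minimizer and $D$ an effective divisor on $X$. For some rational $\epsilon>0$, the valuation $v$ is an lc place of a complement $\Gamma\ge\epsilon D$.*

*Proof.* Enlarging $D$, assume that it is ample and Cartier. Apply Lemma 1 with $s=\delta$, choosing the $L_i$ so that $\alpha_i-L_i$ is ample. Choose each $B_i$ compatible with $v$. Choose $B_1$ compatible also with the filtration by divisibility by the equation of $D$. Then $B_1\ge a_mD$, where
$$a_m\to\frac1{L_1^n}\int_0^\infty\operatorname{vol}(L_1-tD)\,dt .$$
This limit stays bounded away from $0$ as $L_1\to\alpha_1$.

The class $-(K_X+\Delta)-s'\sum L_i$ is ample. Add a general member of its $\mathbb Q$-linear system to $s'\sum B_i$. This gives a klt complement of $(X,\Delta)$ that dominates a fixed multiple of $D$. Its log discrepancy at $v$ tends to $A(v)-\delta S(v)=0$ as $m\to\infty$, $L_i\to\alpha_i$ and $s'\to\delta$.

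Consequently, for a fixed small rational $\epsilon>0$, the pair $(X,\Delta')=(X,\Delta+\epsilon D)$ is log Fano and has klt complements $\Gamma'$ for which $A_{\Gamma'}(v):=A_{X,\Delta'+\Gamma'}(v)$ is arbitrarily small.

On $\mathbb R^r_{>0}$ the functions $A_{\Gamma'}$ are convex and homogeneous, and lie between $0$ and $A$. They therefore have a common Lipschitz constant $C$ near $v$. By Kronecker's theorem, there are integer vectors $p_j$ and reals $q_j\ge1$ such that the errors $p_j-q_jv$ are arbitrarily small and contain $0$ in their convex hull. Then $v$ lies in the cone spanned by the $p_j$, and
$$A_{\Gamma'}(p_j)\le q_jA_{\Gamma'}(v)+C|p_j-q_jv| .$$

Choose first the $p_j$ and then $\Gamma'$ so that the right side is less than $\epsilon_0$. Each $p_j$ is a positive integer multiple of some $\operatorname{ord}_{F_j}$. Lemma 8 gives a complement $\Gamma''$ of $(X,\Delta')$ with all $p_j$ as lc places. By convexity, $v$ is an lc place too. Take $\Gamma=\epsilon D+\Gamma''$. ∎

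Let $M$ be a general very ample divisor on $Y$. Lemma 9 with $D=\pi_*M$ shows that **every minimizer satisfies the hypothesis of (A3)**. That alone controls only the anticanonical ring, and we need a ring that detects all the $\alpha_i$.

Choose $G$-linearized very ample line bundles $H_1,\dots,H_\rho$, with $\rho\geq2$, whose cone contains every $\alpha_i$ in its interior. Replacing them by multiples, we can write $-(K_X+\Delta)\sim_{\mathbb Q}\sum c_jH_j$ with rational $0<c_j<1$. For sufficiently divisible $d$, put
$$R=\bigoplus_{\mathbf m\in\mathbb N^\rho,\ d\,\mid\,\sum m_j}R_{\mathbf m},\qquad R_{\mathbf m}=H^0\Big(X,\sum m_jH_j\Big).$$

**Proposition 10.** *For a minimizer $v$, the ring $\operatorname{gr}_vR$ is finitely generated.*

*Proof.* Let $p:Z=\mathbb P(\bigoplus H_j)\to X$, so that $R$ is the section ring of $\mathcal O_Z(d)$. The coordinate hyperplanes $Z_j$ satisfy $Z_j+p^*H_j\sim\mathcal O_Z(1)$ and $K_{Z/X}+\sum Z_j\sim0$. Put
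$$\Delta_Z=p^*\Delta+\sum(1-c_j)Z_j .$$
Then $(Z,\Delta_Z)$ is klt and $-(K_Z+\Delta_Z)\sim_{\mathbb Q}(\sum c_j)\,\mathcal O_Z(1)$. So it is a log Fano pair.

Let $\tilde v$ be the valuation on $Z$ given on sections by $\tilde v(\sum\sigma_{\mathbf m})=\min v(\sigma_{\mathbf m})$. It is monomial on the log smooth model $Y\times_XZ$, whose boundary consists of the preimages of $\Lambda$ and of the $Z_j$. Also $\operatorname{gr}_{\tilde v}R=\operatorname{gr}_vR$.

Take $H\in|H_1|$ with $v(H)=0$. By Lemma 9, $v$ is an lc place of a complement $\Gamma\ge\epsilon(\pi_*M+H)$, and we may assume $\epsilon<c_1$. For a general $N\in|\mathcal O_Z(1)|$, set
$$\Theta=p^*(\Gamma-\epsilon H)+\sum c_jZ_j-\epsilon Z_1+\epsilon N\ \ge0 .$$

The pair $(Z,p^*(\Delta+\Gamma)+\sum Z_j)$ is locally the product of $(X,\Delta+\Gamma)$ with a toric pair. It is therefore lc Calabi–Yau, with $\tilde v$ as an lc place. The boundary $\Delta_Z+\Theta$ is obtained from its boundary by replacing $\epsilon(p^*H+Z_1)$ with the linearly equivalent general divisor $\epsilon N$. Both divisors have $\tilde v$-value zero. So $\Theta$ is a complement of $(Z,\Delta_Z)$ with lc place $\tilde v$.

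The strict transform of $\Theta$ on $Y\times_XZ$ dominates $\epsilon$ times the sum of the pullbacks of $M$ and $N$. That sum is ample and contains no stratum. Now apply (A3) to $(Z,\Delta_Z)$. ∎

**Proposition 11.** *Let $v$ be a $G$-invariant minimizer. Every $w\in\mathbb R^r_{>0}$ close to $v$ is a $G$-invariant minimizer.*

*Proof.* Trivialize the $H_j$ at $\zeta$ and expand sections in $\kappa(\zeta)[[y_1,\dots,y_r]]$. The weights of $v$ are independent, so a nonzero section has a unique term of least $v$-weight, its initial term.

By Proposition 10, finitely many graded pieces generate $\operatorname{gr}_vR$. Since $G$ is reductive, they lift isomorphically to $G$-submodules $V_a\subset R_{\mathbf m_a}$. The initial terms of the nonzero elements of $V_a$ all have the same exponent. For $w$ near $v$, their $w$-initial terms equal their $v$-initial terms. Indeed, this is an open condition for each section, and it suffices to check it on a basis of each $V_a$.

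Each $R_{\mathbf m}$ has a basis $(\sigma_l)$, consisting of products of elements of the $V_a$, whose $v$-initial terms are linearly independent. These are also their $w$-initial terms. So this one basis is compatible with every such $w$, and each $w(\sigma_l)$ is linear in $w$.

It follows that each step of the $w$-filtration of $R$ is a sum of products of the $V_a$. It is therefore $G$-stable, and $w$ is $G$-invariant.

It also follows that $w\mapsto S_L(w)$ is linear for every rational $L$ in the cone of the $H_j$, on a neighbourhood of $v$ independent of $L$. By continuity the same holds for $S_{\alpha_i}$. Thus $A-\delta S$ is linear and nonnegative near $v$, and vanishes at $v$. So it vanishes near $v$. ∎

**Proof of Theorem A (1) and (2).** It suffices to prove (2). Take $v$ from Proposition 6; it is quasi-monomial by Lemma 7. Choose a nearby rational $w$ and rescale it to have integer weights. By Proposition 11, $w$ is a $G$-invariant divisorial minimizer. By Lemma 9 and (A3), $w=v_{\mathcal X}$ for a $G$-equivariant special test configuration $\mathcal X$.

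Suppose $\delta=1$. Since $v$ is not of the form $\mathrm{wt}_\xi$, there is $f\in\mathbb C(X)^T$ with $v(f)\ne0$. We can choose $w$ so that $w(f)\neq0$.

Assume that $\mathcal X$ is a product. Then $w=\mathrm{wt}_\lambda$ for a one-parameter subgroup $\lambda$ of $\operatorname{Aut}(X,\Delta)$. The stabilizer $P$ of $w$ is the stabilizer of the $\lambda$-weight filtration of the anticanonical ring. It is therefore the semidirect product of the centralizer of $\lambda$ with a normal unipotent group.

Now $G\subset P$ is reductive. By Mostow's conjugacy theorem for maximal reductive subgroups, some $P$-conjugate $\lambda'$ of $\lambda$ commutes with $G$. Then $\lambda'$ lies in $T$ and $w=\mathrm{wt}_{\lambda'}$. This contradicts $w(f)\ne0$. ∎

For rational classes $\alpha_i=L_i$, consider a tuple of normal ample test configurations of the $(X,L_i)$, with non-Archimedean potentials $\phi_i$ in the sense of [BHJ]. Its coupled Ding invariant [FH] is
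$$\inf_v\Big(A(v)+\sum\phi_i(v)\Big)-\sum E^{\rm NA}(\phi_i).$$

**Corollary 12.** *Let $X$ be a Fano manifold. Suppose that this invariant is always nonnegative, and vanishes only on tuples of products. Then $(X;L_1,\dots,L_k)$ is reduced uniformly coupled Ding stable.*

*Proof.* By [FH, Theorem 1.1], it suffices to find a cKE metric invariant under a maximal compact torus. Take $G$ to be a maximal torus. The proof of Proposition 6 uses only the absence of $G_c$-invariant solutions. So if there is none, we obtain $w$ as above.

By Proposition 10, $w$ defines a test configuration of each $(X,L_i)$ with integral central fibre, with $\phi_i(w)=0$ and $E^{\rm NA}(\phi_i)=S_{L_i}(w)$. The Ding invariant of this tuple is at most $\beta(w)$. Either $\beta(w)<0$, or $\beta(w)=0$ and these configurations are not products. Both cases contradict the hypothesis. ∎

## 5. The converse for manifolds

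**Proposition 13.** *Let $X$ be a Fano manifold with a cKE metric, and let $v=\operatorname{ord}_F$. Then $\beta(v)\ge0$. If equality holds, then $v=\mathrm{wt}_\xi$ for a real cocharacter $\xi$ of some torus in $\operatorname{Aut}(X)$.*

*Proof.* Take the cKE forms as the reference forms $\theta_i$. Then $D_1\ge D_1(0)=0$ by Lemma 2, and (5) gives $\beta(v)\ge0$.

Suppose $\beta(v)=0$, and let $u_t$ be the rays of Lemma 3, with sum $U_t$. The function $D_1(u_t)$ is convex, nonnegative, bounded above and zero at $t=0$. So it vanishes identically, and $\mathcal F_1(U_t)=tA(v)$.

We use the equality case of Berndtsson's theorem ([Bn, Theorem 1.2 and §4]; see also [HWN, §4]). It gives a holomorphic vector field whose complex flow $h_z$ satisfies $h_z^*\theta=\theta+dd^cU_{\operatorname{Re}z}$ for $\operatorname{Re}z\ge0$. The maps $h_{iy}$ are isometries of $\theta$, so they lie in a compact torus. Hence $g_t=h_t^{-1}$ is the flow of a real cocharacter $\xi$ of its complexification. By (10),
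$$\nu_t:=e^{-U_t+tA(v)}\mu=(g_t)_*\mu .$$

Let $f\neq0$ be a rational function. Writing $f$ as a quotient of sums of eigenfunctions, we see that $t^{-1}\log|f\circ g_t|^2\to-\mathrm{wt}_\xi(f)$ almost everywhere. So $t^{-1}\log|f|^2\to-\mathrm{wt}_\xi(f)$ in $\nu_t$-probability.

Choose the chart in Lemma 3 so that $f/z^{v(f)}$ is a unit. The shells $\{e^{-t-1}\le|z|^2\le e^{-t}\}$ have $\nu_t$-mass bounded away from zero. On them, $t^{-1}\log|f|^2=-v(f)+O(1/t)$. Therefore $v(f)=\mathrm{wt}_\xi(f)$. ∎

If $v_{\mathcal X}=\mathrm{wt}_\xi$, then $\xi$ is integral because $v_{\mathcal X}$ is integer valued, and $\mathcal X$ is the corresponding product configuration. This proves Theorem A (3).

## 6. Proof of Theorem B

Let $-K_X=\sum L_i$, with the $L_i$ ample $\mathbb Q$-divisors. A test configuration in the sense of [HWN] is a single normal $\mathcal X$ with relatively ample $\mathbb Q$-line bundles $\mathcal L_i$, such that each $(\mathcal X,\mathcal L_i)$ is a test configuration of $(X,L_i)$. Put $\mathcal L=\sum\mathcal L_i$. Written as an intersection number on the compactification over $\mathbb P^1$, their invariant is
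$$\mathrm{DF}=\frac{(\mathcal L+K_{\mathcal X/\mathbb P^1})\cdot\mathcal L^n}{(-K_X)^n}-\sum_ie_i,\qquad e_i=\frac{\mathcal L_i^{n+1}}{(n+1)L_i^n}.$$
K-polystability means that $\mathrm{DF}\ge0$, with equality exactly when $\mathcal X\cong X\times\mathbb C$.

### The manifold

Let $X$ be the blow-up of the diagonal in $\mathbb P^3\times\mathbb P^3$, with exceptional divisor $F$. From now on $H_1,H_2$ denote the two hyperplane classes. The class $Q=H_1+H_2-F$ is pulled back from the Grassmannian of lines.

The variety $X$ embeds in $\mathbb P^3\times\mathbb P^3\times\mathrm{Gr}(2,4)$, so $L=aH_1+bH_2+cQ$ is ample for $a,b,c>0$. We have $-K_X=2(H_1+H_2+Q)$.

The group $\operatorname{Aut}^0(X)$ descends to $\mathbb P^3\times\mathbb P^3$ and preserves the diagonal, so it equals $G=\mathrm{PGL}_4$. The two orbits are $X\setminus F$ and the point–line flag variety $F$. Hence the $G$-invariant valuations are the multiples of $\operatorname{ord}_F$.

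The class $L-tF=(a-t)H_1+(b-t)H_2+(c+t)Q$ is ample for $0\le t<\min(a,b)$, and has volume zero at the endpoint. On $F$ we have $H_1=H_2$. By Weyl's dimension formula, the degree of $xH_1+yQ$ on $F$ is a constant times $xy^2(x+y)^2$.

Put $u=(a+b)/2$, $d=(a-b)/2$, $\varrho=c+u$ and $\sigma=u-t$. Since $-\frac{d}{dt}(L-tF)^6=6(L-tF)^5\cdot F$, there is a constant $C_0>0$ such that
$$L^6=C_0\int_{|d|}^u\sigma(\varrho^2-\sigma^2)^2d\sigma,\qquad S_L(F)=u-\frac{\int_{|d|}^u\sigma^2(\varrho^2-\sigma^2)^2d\sigma}{\int_{|d|}^u\sigma(\varrho^2-\sigma^2)^2d\sigma}. \tag{14}$$
For $-K_X$ we have $(u,d,\varrho)=(2,0,4)$, so $S_{-K_X}(F)=26/35$. Since $A(F)=1$, Theorem A shows that $X$ is Kähler–Einstein.

**Lemma 14.** *If a decomposition of $-K_X$ has $S(F)=1$, then $\delta\ge1$ and there is no cKE metric.*

*Proof.* For $0<\epsilon<1$, the decomposition $((1-\epsilon)\alpha_1,\dots,(1-\epsilon)\alpha_k,-\epsilon K_X)$ has $S(F)<1$. By Theorem A with $G=\mathrm{PGL}_4$, it has a cKE metric. By Lemma 3 its threshold is at least $1$. Letting $\epsilon\to0$ gives $\delta\ge1$.

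If a cKE metric existed, Proposition 13 would give $\operatorname{ord}_F=\mathrm{wt}_\xi$ with $\xi\neq0$. The flow of $\xi$ fixes the centre of $\mathrm{wt}_\xi$ pointwise. This is impossible, because $G$ acts faithfully on $F$. ∎

### The decomposition

Define ample $\mathbb Q$-divisors
$$P=\tfrac{39}{20}(H_1+H_2)+\tfrac1{20}Q,\qquad P'=-K_X-P,$$
$$N_j=-K_X+\tfrac j4(H_1-H_2)\qquad(j=-4,\dots,4).$$
The quotient in (14) is a mean value of $\sigma$, so it increases with either endpoint of integration. For $\varrho=2$ and the interval $[0,2]$ it equals $32/35$. Therefore
$$p:=S_P(F)+S_{P'}(F)>\tfrac{39}{20}-\tfrac{32}{35}>1,\qquad q:=\tfrac19\sum_jS_{N_j}(F)\le\tfrac{26}{35}<1 .$$

Both $p$ and $q$ are rational. Let $t=(1-q)/(p-q)\in(0,1)$, and let $L_1,\dots,L_{11}$ be
$$tP,\qquad tP',\qquad \tfrac{1-t}9N_j\quad(j=-4,\dots,4).$$
They sum to $-K_X$, and $S(F)=tp+(1-t)q=1$. By Lemma 14, $\beta\ge0$ and there is no cKE metric.

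### K-polystability

Let $(\mathcal X,(\mathcal L_i))$ be a test configuration in the sense of [HWN], with central fibre $\sum b_aF_a$. Put
$$v_a=b_a^{-1}\operatorname{ord}_{F_a}|_{\mathbb C(X)},\qquad m_a=b_a(F_a\cdot\mathcal L^6)/(-K_X)^6 .$$
Then $m_a>0$ and $\sum m_a=1$. On a model dominating both $\mathcal X$ and $X\times\mathbb P^1$, the difference of the pullbacks of $\mathcal L_i$ and $L_i$ is a divisor supported over $0$. Write its coefficient along $F_a$ as $b_a\phi_{ia}$. We use three facts from [BHJ, §§4, 5, 7].

- The coefficient of $K_{\mathcal X/\mathbb P^1}-K_X$ along $F_a$ is $b_a(A(v_a)+1)-1$.
- The filtration of $(\mathcal X,\mathcal L_i)$ satisfies $\mathrm{Fil}^\lambda H^0(mL_i)\subset\{\sigma:v_a(\sigma)+m\phi_{ia}\ge\lambda\}$.
- Its limit measure has mean $e_i$, and the minimum of its support is $\min_a\phi_{ia}$.

The first fact gives
$$\mathrm{DF}=\sum_am_a\Big[\beta(v_a)+\Big(1-\frac1{b_a}\Big)+\sum_i\big(S_{L_i}(v_a)+\phi_{ia}-e_i\big)\Big]. \tag{15}$$
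The other two give $e_i\le S_{L_i}(v_a)+\phi_{ia}$. So every term in (15) is nonnegative, and $\mathrm{DF}\ge0$. For a product, inverting the one-parameter subgroup changes the sign of $\mathrm{DF}$, so $\mathrm{DF}=0$.

Conversely, suppose $\mathrm{DF}=0$. Then $b_a=1$, $\beta(v_a)=0$ and $e_i=S_{L_i}(v_a)+\phi_{ia}$ for all $i$ and $a$. We show in three steps that $\mathcal X$ is a product.

**Step 1: polynomiality.** The two nested filtrations in the second fact have equal means, hence equal limit measures. The measure of the larger one is supported in $[\phi_{ia},\infty)$. So $\phi_{ia}=\min_{a'}\phi_{ia'}$ for every $a$. Shifting linearizations does not change $\mathrm{DF}$, so we may assume that all $\phi_{ia}=0$.

Now $\mathcal L_i$ is obtained by pulling $L_i$ back to the common model and pushing it forward to $\mathcal X$. This operation is linear in $L_i$. The corresponding extensions $\mathcal N_j$ of $N_j$ therefore depend affinely on $j$, and $\mathcal N_0=\mathcal L$. Hence
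$$N_j^6\,S_{N_j}(v_a)=\mathcal N_j^7/7\quad\text{is a polynomial in $j$ of degree at most }7. \tag{16}$$

**Step 2: a linear relation.** Let $\epsilon_i$ be small real numbers with $\sum\epsilon_iL_i=0$ and $\sum\epsilon_iS_{L_i}(F)=0$. Lemma 14 applies to both decompositions $((1\pm\epsilon_i)L_i)$. Since $\beta(v_a)=0$, it gives $\sum\epsilon_iS_{L_i}(v_a)=0$. By linear algebra, there are a linear form $\ell_a$ on $\operatorname{Pic}(X)_{\mathbb R}$ and a number $\lambda_a$ such that
$$S_{L_i}(v_a)=\ell_a(L_i)+\lambda_aS_{L_i}(F)\qquad(1\le i\le11). \tag{17}$$
By homogeneity, (17) also holds for the $N_j$.

**Step 3: $\lambda_a=0$.** The eighth difference
$$\nabla f=\sum_{j=-4}^4(-1)^j\binom8{j+4}f(j)$$
annihilates polynomials of degree at most $7$. Multiply (17) for $N_j$ by $N_j^6$ and apply $\nabla$. By (16), we get $\lambda_a\nabla\big(N_j^6S_{N_j}(F)\big)=0$.

On the other hand, (14) gives
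$$N_j^6S_{N_j}(F)=2N_j^6-C_0g(2)+C_0\,g(|j|/4),\qquad g(x)=\tfrac{256}3x^3-\tfrac{32}5x^5+\tfrac17x^7 .$$
Direct computation gives $\nabla|j|^3=32$, $\nabla|j|^5=-160$ and $\nabla|j|^7=4832$. All three terms of $g$ thus contribute positively, so $\nabla\big(N_j^6S_{N_j}(F)\big)>0$. Hence $\lambda_a=0$.

It follows that, for every $a$,
$$A(v_a)=\sum_iS_{L_i}(v_a)=\ell_a(-K_X)=S_{N_0}(v_a)=\frac{\mathcal L^7}{7(-K_X)^6}.$$
Formula (15) with $k=1$ now shows that the ordinary Donaldson–Futaki invariant of $(\mathcal X,\mathcal L)$ vanishes. By Berman's theorem [Be], a normal test configuration of a Kähler–Einstein Fano manifold with vanishing invariant is a product. So $\mathcal X\cong X\times\mathbb C$. The decomposition is therefore K-polystable in the sense of [HWN], and Theorem B is proved. ∎
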